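\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\numberwithin{equation}{section}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\allowdisplaybreaks

\title[Uniqueness with Intermediate Waves]{On Uniqueness of Solutions with Intermediate Waves to $n\times n$ Conservation Laws under a Single Entropy Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $2\times2$ systems and for the Euler equations, small $BV$ solutions are known to be unique in a class of entropy solutions with no bound on the total variation. In those results every shock belongs to the first or the last characteristic family. The contraction on which they rest can fail for intermediate shocks, as Kang and Vasseur showed for magnetohydrodynamics. We prove weak/$BV$ uniqueness and H\"older stability, with waves in all families, for a class of $n\times n$ systems. The class contains the symmetric systems of every size, plane elastodynamics, and the magnetohydrodynamic system of Kang and Vasseur. The competing solution verifies one entropy inequality and has finite $p$-variation for some $p<3$, of any size. In general we ask that its amplitude be small. For genuinely nonlinear symmetric systems without sonic jumps it may be large. The method is to let the entropy itself change across each wave, and not only its coefficient.
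\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for a system of $n$ conservation laws,
\begin{equation}\label{system}
\begin{cases}
u_t+(f(u))_x=0,\\
u(x,0)=u^0(x).
\end{cases}
\end{equation}
The flux $f$ is smooth on an open convex set $\mathcal V\subset\R^n$, and a state $d\in\mathcal V$ is fixed. Near $d$ we assume that $f'$ has eigenvalues $\lambda_1<\dots<\lambda_n$, with right and left eigenvectors $r_i,l_i$ normalized by $l_i\cdot r_i=1$. We also assume that near $d$ each field is either \emph{genuinely nonlinear}, in which case we take $\nabla\lambda_i\cdot r_i=-1$, or \emph{linearly degenerate}. The fields $1$ and $n$ are called \emph{extremal}, and the others \emph{intermediate}.

A smooth function $\theta$, convex or not, is an \emph{entropy} if there is a function $q_\theta$ with $q_\theta'=\theta'f'$. We assume that the system has an entropy $\eta$ with $\eta''>0$. A bounded weak solution $u$ on $\R\times[0,T)$ is \emph{entropic} for $\theta$ if
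\begin{equation}\label{entropic}
\int_0^T\!\!\int_\R\big[\phi_t\,\theta(u)+\phi_x\,q_\theta(u)\big]\,dx\,dt+\int_\R\phi(x,0)\,\theta(u^0(x))\,dx\ge0
\end{equation}
for all Lipschitz $\phi\ge0$ with compact support in $\R\times[0,T)$. We always use the representative of $u$ which is weakly continuous in time.

Data of small total variation give rise to global entropic solutions (Glimm \cite{Glimm}), and these form a Lipschitz semigroup in $L^1$ \cite{BCP,BLY,BB}. Uniqueness was first proved under additional regularity conditions \cite{BL,Bbook}. Those conditions were removed by Bressan and Guerra \cite{BG} and by Bressan and De Lellis \cite{BDL}. These theorems hold for every $n$, but they assume that the competing solution also has small total variation at all times. When $n\ge3$ this does not follow from small amplitude, since resonant interactions can amplify the variation without bound \cite{JMR}.

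Krupa and Vasseur \cite{KV} proposed a way to enlarge the class. One approximates an arbitrary entropic solution in $L^2$ by a function with many discontinuities, and lets the solution dictate how they move. With this method they recovered, under a trace assumption, the scalar single entropy theorem of Panov \cite{Panov} and De Lellis, Otto and Westdickenberg \cite{DOW}. Their stated goal was systems. The goal was reached for $2\times2$ systems by Chen, Krupa and Vasseur \cite{CKV}, using the estimates of \cite{GKV}. Chen, Faile and Krupa made the result quantitative \cite{CFK1}. For the full Euler system, see \cite{CFK2} and the references there. Some regularity of the competing solution is needed in these results, as a recent example of Krupa shows \cite{Krupa}.

In all of this work, as in DiPerna's uniqueness theorem \cite{DiPerna}, the shocks are extremal. To explain why, we recall the \emph{relative entropy} and its flux \cite{Daf79,DiPerna}:
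\begin{align*}
\theta(a|b)&\coloneqq\theta(a)-\theta(b)-\theta'(b)(a-b),\\
q_\theta(a;b)&\coloneqq q_\theta(a)-q_\theta(b)-\theta'(b)(f(a)-f(b)).
\end{align*}
Given a shock $(u_L,u_R)$, the theory of $a$-contraction looks for numbers $a_L,a_R>0$ and a shift $h$ such that
\[
a_L\int_{-\infty}^{h(t)}\eta(u|u_L)\,dx+a_R\int_{h(t)}^{\infty}\eta(u|u_R)\,dx
\]
does not increase. A wave of another family may be amplified when it crosses the shock, and this is paid for if the wave passes to the side with the smaller coefficient. All other families cross an extremal shock in the same direction. An intermediate shock is crossed in both directions, and it can happen that no pair $a_L,a_R$ works. Kang and Vasseur \cite{KaV} proved that this is so for intermediate shocks of plane isentropic magnetohydrodynamics.

We use two different entropies on the two sides of the shock. Their difference is convex in the directions of the faster families and concave in the directions of the slower ones. Every wave that crosses then loses weight.

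\begin{definition}\label{def:sep}
The $i$-th field is \emph{separated} at $d$ if there is an entropy $\zeta_i$, defined near $d$, such that
\begin{equation}\label{sep}
(\lambda_j-\lambda_i)\,\zeta_i''(r_j,r_j)>0\quad\text{at $d$, for all }j\ne i.
\end{equation}
\end{definition}

The extremal fields are always separated, by $\eta$ and $-\eta$. For a Hamiltonian system, invariance under translation supplies a second entropy, and in the examples below it separates the intermediate fields. Definition \ref{def:sep} concerns the system only. No inequality involving $\zeta_i$ will be imposed on the solution. We derive the inequalities we need from \eqref{entropic} for $\eta$, in the following class.

\begin{definition}\label{def:var}
Let $p\ge1$. For a right-continuous function $w$ on an interval $I$, set
\[
V_p(w;I)\coloneqq\sup\sum_k|w(x_{k+1})-w(x_k)|^p,
\]
the supremum being over increasing sequences in $I$. We say that $u$ has \emph{finite $p$-variation} if $u(\cdot,t)$ has a right-continuous representative for almost every $t$, and $t\mapsto V_p(u(\cdot,t);[-R,R])$ belongs to $L^1_{\rm loc}(0,T)$ for every $R$.
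\end{definition}

Every bounded function in $BV_{\rm loc}(\R\times(0,T))$ has finite $p$-variation for some $p<3$. So does every function that is H\"older continuous with exponent greater than $1/3$. Nothing is required of the variation as $t\to0$.

\begin{theorem}[Main theorem]\label{main}
Assume one of the following.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item\label{caseA} Every field is separated at $d$, and $\U$ is the closed ball $B_\delta$ with center $d$ and sufficiently small radius $\delta$.
\item\label{caseB} The system is symmetric, that is, $f=\nabla G$ and $\eta=|u|^2/2$. Every field is genuinely nonlinear at $d$. The set $\U\subset\mathcal V$ is any compact convex neighborhood of $d$ such that
\begin{equation}\label{nosonic}
f(u)-f(d)\ne\lambda_i(d)(u-d)\quad\text{for all }u\in\U\setminus\{d\}\text{ and all }i.
\end{equation}
\end{enumerate}
Then there are $\varepsilon_0,C,\Lambda>0$ with the following property. Let $\bar u$ be the semigroup solution with data $\bar u^0$, where $\|\bar u^0-d\|_{L^\infty}+\TV(\bar u^0)\le\varepsilon\le\varepsilon_0$. Let $u:\R\times[0,T)\to\U$ be a weak solution of \eqref{system} which is entropic for $\eta$ and has finite $p$-variation for some $p<3$.

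Then for all $R>0$ and $0\le t<T$,
\begin{equation}\label{holder}
\int_{-R}^R|u(x,t)-\bar u(x,t)|^2\,dx\le C\big(E^2+\varepsilon^{3/2}\sqrt t\,E\big),\qquad E\coloneqq\|u^0-\bar u^0\|_{L^2(-R-\Lambda t,R+\Lambda t)}.
\end{equation}
In particular, $u=\bar u$ if $u^0=\bar u^0$.
\end{theorem}

None of the constants, including $\delta$, depends on $p$ or on the variation of $u$. The exponent $1/2$ in the resulting H\"older estimate is optimal already for Burgers' equation \cite{CFK1}. Condition \eqref{nosonic} holds whenever the Rankine--Hugoniot discontinuities issuing from $d$ satisfy the strict Lax inequalities in one of their two orientations.

\begin{corollary}\label{examples}
Under the standing assumptions on the fields, case \ref{caseA} of Theorem \ref{main} applies to:
\begin{enumerate}[label=\textup{(\alph*)}]
\item every symmetric system $u_t+(\nabla G(u))_x=0$, for every $n$;
\item every system
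\begin{equation}\label{elastic}
y_t-z_x=0,\qquad z_t-(\nabla W(y))_x=0,\qquad y,z\in\R^2,\quad W''>0,
\end{equation}
with $\eta=|z|^2/2+W(y)$.
\end{enumerate}
In particular it applies to plane isentropic magnetohydrodynamics in Lagrangian coordinates. This is \eqref{elastic} with $W=e(y_1)+B_0^2y_2^2/(2y_1)$, where $e''>0>e'''$ and $B_0\ne0$. The standing assumptions hold at every state with $y_1>0$ and $y_2\ne0$.
\end{corollary}

Here $y_1$ is the specific volume and $B_0y_2/y_1$ is the transverse magnetic field. To our knowledge, Theorem \ref{main} is the first weak/$BV$ theorem for these systems when $n\ge3$. It appears to be new even for a single weak slow magnetohydrodynamic shock compared with $BV$ solutions of small amplitude. We do not settle the question for all systems with a convex entropy. Magnetohydrodynamics with entropy waves or Alfv\'en waves is not covered, and the solution $\bar u$ must be small.

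Several parts of the proof come from earlier work. Following a weak shock along a generalized characteristic of the other solution goes back to DiPerna \cite{DiPerna}. Weights which decrease along each transversal family were used by Goodman \cite{Goodman} for viscous shocks and by Bressan, Liu and Yang \cite{BLY} in $L^1$. Front tracking with shifts, with a weight built from Glimm's functional, is from \cite{CKV}. The idea of inserting the dissipation of the shifts into the error formula for the semigroup is from \cite{CFK1}. What we add is the use of weights that take values in a space of entropies, the contraction this gives for waves of every family, and the passage from one entropy inequality to all those that are needed.

The plan of the paper is as follows. Section \ref{sec:prelim} collects preliminary facts. In Section \ref{sec:shift} we construct the shift for a single wave. In Section \ref{sec:mainprop} we prove the main proposition, which gives a piecewise constant function of small variation that stays close to $u$. Section \ref{sec:end} deduces Theorem \ref{main}. The Appendix contains the proofs of the single entropy lemma and of Corollary \ref{examples}.

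\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ may change from line to line. They never depend on the solution $u$. We write
\[
F_\theta(a,b,\mu)\coloneqq q_\theta(a;b)-\mu\,\theta(a|b)
\]
for the flux of relative entropy through a curve of speed $\mu$. It is linear in $\theta$. A \emph{jump} is a triple $(u_-,u_+,\mu)$ with $f(u_+)-f(u_-)=\mu(u_+-u_-)$, where we allow $u_-=u_+$. Its \emph{production} is
\[
\Pi_\theta\coloneqq q_\theta(u_+)-q_\theta(u_-)-\mu(\theta(u_+)-\theta(u_-)).
\]
The jump is \emph{admissible} if $\Pi_\eta\le0$.

\begin{lemma}[Identities for the flux]\label{identities}
Let $\theta$ be an entropy. Near $d$ we have $\theta''(r_j,r_k)=0$ for $j\ne k$, and so $\theta''r_i=\theta''(r_i,r_i)\,l_i$. Moreover,
\begin{align}
\nabla_bF_\theta(a,b,\mu)&=-\theta''(b)\big[f(a)-f(b)-\mu(a-b)\big],\label{F1}\\
F_\theta(a,b,\mu)&=\tfrac12\theta''(b)\big(a-b,(f'(b)-\mu)(a-b)\big)+O(|a-b|^3),\label{F2}
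\end{align}
and for every jump and every state $b$,
\begin{equation}\label{F3}
F_\theta(u_+,b,\mu)-F_\theta(u_-,b,\mu)=\Pi_\theta.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $q_\theta'=\theta'f'$ shows that $\theta''f'$ is symmetric, which gives the first claim. Formulas \eqref{F1} and \eqref{F3} follow from the definitions. Formula \eqref{F2} follows from $\nabla_aF_\theta=(\theta'(a)-\theta'(b))(f'(a)-\mu)$.
\end{proof}

We recall Lax's description of small jumps \cite{Lax57,Lax71}; see also \cite[Chapter 8]{Dbook}. There are smooth functions $S_i(u,s)=u+s\,r_i(u)+O(s^2)$ and $\sigma_i(u,s)$, with $\sigma_i(u,0)=\lambda_i(u)$, such that the nontrivial jumps near $d$ are the triples $(u,S_i(u,s),\sigma_i(u,s))$. For a genuinely nonlinear field,
\begin{equation}\label{lax}
\sigma_i(u,s)=\lambda_i(u)-\frac s2+O(s^2),\qquad
\Pi_\theta(u,s)=-\frac{\theta''(u)(r_i,r_i)}{12}\,s^3+O(s^4),
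\end{equation}
so the jump is admissible exactly when $s\ge0$. For a linearly degenerate field, $S_i(u,\cdot)$ is the flow of $r_i$, the speed is $\lambda_i(u)$, and $\Pi_\theta=0$ for every entropy.

An \emph{$i$-wave of strength $\alpha$} is a pair $(u_L,u_R)$ of one of the following kinds:
\begin{itemize}
\item a \emph{shock}: the field is genuinely nonlinear, $\alpha>0$, and $u_R=S_i(u_L,\alpha)$;
\item a \emph{contact}: the field is linearly degenerate and $u_R=S_i(u_L,\alpha)$;
\item a \emph{rarefaction}: the field is genuinely nonlinear, $\alpha<0$, and $u_R$ is the image of $u_L$ under the flow of $r_i$ at time $\alpha$.
\end{itemize}
For shocks and contacts we write $\sigma\coloneqq\sigma_i(u_L,\alpha)$.

In case \ref{caseB}, $G$ is an entropy with flux $|f|^2/2$, and we take $\zeta_i\coloneqq G-\lambda_i(d)\eta$. This satisfies \eqref{sep}. For every $\mu\in\R$,
\begin{equation}\label{square}
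F_{G-\mu\eta}(a,b,\mu)=\tfrac12\big|f(a)-f(b)-\mu(a-b)\big|^2,
\end{equation}
because both sides vanish at $b=a$ and have the same gradient in $b$, by \eqref{F1}. By \eqref{square} and \eqref{F3} with $b=u_-$, every jump has $\Pi_G=\mu\Pi_\eta$. The speeds of nontrivial jumps in $\U$ are bounded. Hence
\begin{equation}\label{compare}
|\Pi_{\zeta_i}|\le C|\Pi_\eta|\quad\text{for every jump with states in }\U.
\end{equation}
In case \ref{caseA}, \eqref{compare} follows from \eqref{lax}, with $C$ independent of $\delta$.

A \emph{weight} is an entropy $\theta=(1+b_0)\eta+\sum_{i=1}^nb_i\zeta_i$. We put $\|\theta-\eta\|\coloneqq\sum_{i=0}^n|b_i|$. By \eqref{compare}, we can fix $\kappa>0$ such that every weight with $\|\theta-\eta\|\le\kappa$ satisfies
\begin{equation}\label{goodweight}
\theta''\ge\tfrac12\eta''\ \text{ on }\U,\qquad\Pi_\theta\le\tfrac12\Pi_\eta\ \text{ for admissible jumps in }\U.
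\end{equation}
For these weights, $\theta(a|b)$ is comparable to $|a-b|^2$ on $\U\times\U$.

From now on $u$ is a solution as in Theorem \ref{main}. For almost every $t$, the function $u(\cdot,t)$ has one-sided limits at every point. By dominated convergence, for every Lipschitz curve $h$ and every $T'<T$,
\[
\lim_{\omega\to0^+}\int_0^{T'}\esssup_{0<y<\omega}\big|u(h(t)\pm y,t)-u(h(t)\pm,t)\big|\,dt=0.
\]
This is the \emph{strong trace property} of Leger and Vasseur \cite{LV}.

\begin{lemma}[One entropy inequality implies the others]\label{single}
The solution $u$ is entropic for every weight $\theta$ with $\|\theta-\eta\|\le\kappa$.
\end{lemma}

The proof is in Section \ref{app:single}. After this lemma, the $p$-variation of $u$ is used only through the strong trace property.

\begin{lemma}[Behavior along curves]\label{curves}
Let $\theta$ be a weight with $\|\theta-\eta\|\le\kappa$, and let $b\in\U$.
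\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{cur1} If $h$ is Lipschitz, then $(u(h(t)-,t),u(h(t)+,t),\dot h(t))$ is an admissible jump for almost every $t$.
\item\label{cur2} Let $V:\U\to\R$ be continuous. From every point there issues a Lipschitz curve $h$ such that $\dot h(t)$ lies between $V(u(h(t)-,t))$ and $V(u(h(t)+,t))$ for almost every $t$.
\item\label{cur3} If $h_1<h_2$ are Lipschitz on an open interval of time, then on this interval, in the sense of distributions,
\[
\frac d{dt}\int_{h_1(t)}^{h_2(t)}\theta(u|b)\,dx\le F_\theta\big(u(h_1+,t),b,\dot h_1\big)-F_\theta\big(u(h_2-,t),b,\dot h_2\big).
\]
\item\label{cur4} For a bounded interval $I$, the function $t\mapsto\int_I\theta(u|b)\,dx$ has essential one-sided limits. The right limit never exceeds the left limit. At $t=0$ the right limit is at most $\int_I\theta(u^0|b)\,dx$.
\end{enumerate}
\end{lemma}

\begin{proof}
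Parts \ref{cur1} and \ref{cur2} hold for every entropic solution with the strong trace property; see \cite[Lemma 6 and Proposition 1]{LV} and \cite[Lemma 3.5]{KV}. By Lemma \ref{single} and \eqref{system}, $u$ is entropic for $\theta(\cdot|b)$, with flux $q_\theta(\cdot\,;b)$. Test this inequality with a function of time multiplied by a cutoff in $x$, which rises linearly from $0$ to $1$ on $[h_1,h_1+\omega]$ and falls back to $0$ on $[h_2-\omega,h_2]$. Letting $\omega\to0$ and using the strong traces gives \ref{cur3}. When $h_1$ and $h_2$ are constant, the same computation shows that $\int_I\theta(u|b)\,dx-Ct$ is essentially nonincreasing and is bounded by its value on the initial data. This gives \ref{cur4}.
\end{proof}

Finally we state what we use from the $L^1$ theory; see \cite{BCP,BLY,BB} and \cite[Theorem 2.9 and Chapters 8--9]{Bbook}. Given $R>0$ and a time $t_1$, put
\[
I(t)\coloneqq\big(-R-\Lambda(t_1-t),\,R+\Lambda(t_1-t)\big).
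\]

\begin{theorem}[The standard semigroup]\label{semigroup}
There are $\varepsilon_*,L>0$ such that the following holds for every sufficiently large $\Lambda$. Let $\mathcal D$ be the set of $w$ with $\mathcal N(w)\coloneqq\|w-d\|_{L^\infty}+\TV(w)\le\varepsilon_*$. Each $w\in\mathcal D$ is the initial value of an entropic solution $\mathcal S_tw$, with $\mathcal N(\mathcal S_tw)\le L\mathcal N(w)$. If $w$ is piecewise constant, then for small $t$ this solution consists of the Lax solutions of the Riemann problems. For $w,\tilde w\in\mathcal D$,
\begin{equation}\label{lip}
\|\mathcal S_{t_1}w-\mathcal S_{t_1}\tilde w\|_{L^1(-R,R)}\le L\|w-\tilde w\|_{L^1(I(0))}.
\end{equation}
If $\psi:[0,t_1]\to\mathcal D$ is Lipschitz for the $L^1$ distance, then
\begin{equation}\label{errorformula}
\|\psi(t_1)-\mathcal S_{t_1}\psi(0)\|_{L^1(-R,R)}\le L\int_0^{t_1}\liminf_{\omega\to0^+}\frac{\|\psi(t+\omega)-\mathcal S_\omega\psi(t)\|_{L^1(I(t+\omega))}}{\omega}\,dt.
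\end{equation}
\end{theorem}

\section{Construction of the shift}\label{sec:shift}

Fix disjoint compact intervals $J_1,\dots,J_n$ with $\lambda_i(d)$ in the interior of $J_i$. Consider an $i$-wave $(u_L,u_R)$ of strength $\alpha$ and a weight $\theta_R$. For a constant $A$ to be chosen, define
\begin{equation}\label{thetajump}
\theta_L\coloneqq\theta_R+A|\alpha|\zeta_i.
\end{equation}
For a jump $(u_-,u_+,\mu)$, define
\begin{equation}\label{defD}
D\coloneqq F_{\theta_R}(u_+,u_R,\mu)-F_{\theta_L}(u_-,u_L,\mu).
\end{equation}
The aim of this section is the following result.

\begin{proposition}[Existence of the shift function]\label{shift}
There are $A,c,C,\varepsilon_1>0$ such that the following holds whenever $|u_L-d|+|\alpha|+\|\theta_R-\eta\|\le\varepsilon_1$. From every point of $\R\times[0,T)$ there issues a Lipschitz curve $h$, with $\dot h\in J_i$, such that for almost every $t$, with $u_\pm=u(h(t)\pm,t)$ and $\mu=\dot h(t)$:
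\begin{enumerate}[label=\textup{(\alph*)}]
\item if the wave is a shock or a contact, then $D\le-c|\alpha|\,|\dot h-\sigma|^2$;
\item if the wave is a rarefaction, then $\dot h=\lambda_i(u_R)$ and $D\le C\alpha^2$.
\end{enumerate}
\end{proposition}

\subsection{Lemmas needed for Proposition \ref{shift}}

In this subsection $i$ is fixed. We write $\zeta=\zeta_i$, $\lambda=\lambda_i(d)$, $r=r_i(d)$, $l=l_i(d)$ and $m=\eta''(d)(r,r)>0$. We decompose vectors as $v=ar+v^\perp$, where $a=l\cdot v$. Recall that $l\cdot f''(d)(r,r)=\nabla\lambda_i(d)\cdot r$.

\begin{lemma}[Structural lemma for nearby states]\label{near}
There are $A_0,c,C>0$ such that the following holds if $A\ge A_0$ and $\delta$ is sufficiently small, depending on $A$. Let $u_L,u_R,u_-\in B_\delta$, let $\|\theta_R-\eta\|\le\delta$, and let $(u_-,u_+,\mu)$ be an admissible jump in $\U$.
\begin{enumerate}[label=\textup{(\alph*)}]
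\item\label{near1} Suppose that $u_+=S_i(u_-,s)\in B_\delta$ and $\mu=\sigma_i(u_-,s)$. If the wave is a shock, then
\[
D\le-c\alpha\big(|u_--u_L|^2+|\mu-\sigma|^2\big).
\]
If it is a contact, then $D\le-c|\alpha|\,|\mu-\sigma|^2$.
\item\label{near2} If the wave is a rarefaction and $\mu=\lambda_i(u_R)$, then $D\le C\alpha^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $A$ or $\delta$. Write $\theta=\theta_R$. Then
\begin{equation}\label{split}
D=D_0-A|\alpha|F_\zeta(u_-,u_L,\mu),\qquad D_0\coloneqq F_\theta(u_+,u_R,\mu)-F_\theta(u_-,u_L,\mu).
\end{equation}
By \eqref{F3},
\begin{equation}\label{D0}
D_0=\Pi_\theta+F_\theta(u_-,u_R,\mu)-F_\theta(u_-,u_L,\mu).
\end{equation}
In every case $|\mu-\lambda|\le C\delta$. The quadratic form $\zeta''(d)(\cdot,(f'(d)-\lambda)\,\cdot)$ is diagonal in the basis $r_j(d)$. Its $i$-th entry is zero, and its other entries are positive by \eqref{sep}. Thus \eqref{F2} gives $c_0>0$ such that
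\begin{equation}\label{Z}
F_\zeta(u_L+v,u_L,\mu)\ge c_0|v^\perp|^2-C\delta|v|^2\qquad\text{for }|v|\le C\delta.
\end{equation}

\emph{Case of a shock.} Put $v=u_--u_L$ and $\tau=s-\alpha$. Since the jump is admissible, $\tau\ge-\alpha$. Consider
\[
\mathcal R\coloneqq D_0-\Pi_\theta(u_-,\tau)
\]
as a smooth function of $(u_L,\alpha,v,\tau)$ near $(d,0,0,0)$, with no restriction on signs. It is linear in $\theta$. By \eqref{D0}, it vanishes when $\alpha=0$. It is also $O(|v|^2+\tau^2)$. Indeed $|u_+-u_R|\le C(|v|+|\tau|)$, so this follows from \eqref{F2} and \eqref{lax}. By Taylor's formula, $\mathcal R$ is $\alpha$ times a quadratic form in $(v,\tau)$ with smooth coefficients. Freezing the coefficients, we get
\begin{equation}\label{taylor}
\mathcal R=\alpha\big[\mathcal Q(v,\tau)+O(\delta)(|v|^2+\tau^2)\big],
\end{equation}
where $\mathcal Q$ is the quadratic part of $\partial_\alpha\mathcal R$ at $\alpha=0$, $u_L=d$, $\theta=\eta$. By \eqref{D0} and \eqref{F1}, this derivative is
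\[
\partial_s\Pi_\eta(d+v,\tau)-m\,l\cdot\big[f(d+v)-f(d)-\sigma_i(d+v,\tau)\,v\big].
\]
Take $v=ar$. Then $\sigma_i=\lambda-a-\tau/2+O(a^2+\tau^2)$, and by \eqref{lax},
\[
\mathcal Q(ar,\tau)=-\frac m4\tau^2-m\Big[a\Big(a+\frac\tau2\Big)-\frac{a^2}2\Big]=-\frac m4N,\qquad N\coloneqq a^2+(a+\tau)^2.
\]
Note that $\tau^2\le2N$. If $\tau\ge0$, then $\Pi_\theta(u_-,\tau)\le0$. If $-\alpha\le\tau<0$, then
\[
\Pi_\theta(u_-,\tau)\le\Big(\frac m{12}+C\delta\Big)\alpha\tau^2\le\Big(\frac m6+C\delta\Big)\alpha N.
\]
The remaining terms of $\mathcal Q(v,\tau)$ are bounded by $C|v^\perp|(\sqrt N+|v^\perp|)$. So \eqref{taylor} and Young's inequality give, for small $\delta$,
\[
D_0\le\alpha\Big(-\frac m{24}N+C|v^\perp|^2\Big).
\]
We insert this and \eqref{Z} in \eqref{split}. If $Ac_0\ge C+1$ and $A\delta$ is small, then $D\le-c\alpha(|v|^2+\tau^2)$. The claim follows, since $|\mu-\sigma|\le C(|v|+|\tau|)$.

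\emph{Case of a contact.} The states $u_\pm$ lie on one integral curve of $r_i$, on which $\lambda_i=\mu$. Any two points of this curve form a jump of speed $\mu$ with no production. By \eqref{F3}, the functions $F_\theta(\cdot,b,\mu)$ and $F_\zeta(\cdot,b,\mu)$ are constant along the curve. Let $u_L+v$ be the point of the curve with $l\cdot v=0$. Then $v=v^\perp$, $|v|\le C\delta$, and $\mu=\lambda_i(u_L+v)$. Moreover,
\[
D_0=F_\theta\big(S_i(u_L+v,\alpha),S_i(u_L,\alpha),\mu\big)-F_\theta(u_L+v,u_L,\mu).
\]
This is a smooth function of $(u_L,\alpha,v)$ which vanishes for $\alpha=0$ and is $O(|v|^2)$. Hence $D_0\le C|\alpha||v|^2$. By \eqref{split} and \eqref{Z}, $D\le-|\alpha||v|^2$ for large $A$ and small $\delta$. Finally $|\mu-\sigma|\le C|v|$.

\emph{Case of a rarefaction.} Put $v=u_--u_L$. We have $\Pi_\theta\le0$ by \eqref{goodweight}, and $\mu=\lambda_i(u_L)+O(\alpha)$. Since $\alpha<0$, \eqref{D0} and \eqref{F1} give
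\begin{align*}
D_0&\le|\alpha|\,\theta''(u_L)r_i(u_L)\cdot\big[f(u_-)-f(u_L)-f'(u_L)v\big]+C\alpha^2\\
&\le|\alpha|\Big(\frac m2\,l\cdot f''(d)(v,v)+C\delta|v|^2\Big)+C\alpha^2
\le|\alpha|\Big(-\frac m4a^2+C|v^\perp|^2\Big)+C\alpha^2.
\end{align*}
We conclude from \eqref{split} and \eqref{Z} as before.
\end{proof}

The next lemma is needed only in case \ref{caseB}. For $u\in\U$, let $v=u-d$ and $g=g(u)\coloneqq f(u)-f(d)-\lambda v$. Define
\[
\Delta^\pm(u,\mu)\coloneqq\mp\,r\cdot\big(g+(\lambda-\mu)v\big)-A\,F_\zeta(u,d,\mu).
\]
These functions are affine in $\mu$. Suppose that $|u_L-d|+|\alpha|+\|\theta_R-\eta\|\le\varepsilon_1$. Then \eqref{F1} gives, uniformly for $u\in\U$ and $\mu\in J_i$,
\begin{equation}\label{firstorder}
F_{\theta_R}(u,u_R,\mu)-F_{\theta_L}(u,u_L,\mu)=|\alpha|\big(\Delta^\pm(u,\mu)+O(A\varepsilon_1)\big),
\end{equation}
with the sign $+$ for a shock and $-$ for a rarefaction.

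\begin{lemma}[Structural lemma for distant states]\label{far}
In case \ref{caseB}, we can choose $A$ and $\delta$ as in Lemma \ref{near}, and a continuous $V:\U\to J_i$ with $V=\lambda_i$ on $B_{\delta/2}$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{far1} $\Delta^+(u,V(u))<0$ and $\Delta^-(u,\lambda)<0$ for all $u\in\U\setminus\{d\}$;
\item\label{far2} if a jump in $\U$ has $\Pi_\eta=0$ and $\mu$ lies between $V(u_-)$ and $V(u_+)$, then $\mu=V(u_-)=V(u_+)$.
\end{enumerate}
Any sufficiently large $A$, and then any sufficiently small $\delta$, will do.
\end{lemma}

\begin{proof}
The eigenvectors are orthogonal, $m=|r|^2$, and $r\cdot v=ma$. By Taylor's formula,
\[
g=(f'(d)-\lambda)v^\perp+O(|v|^2),\qquad r\cdot g=-\frac m2a^2+O\big(|v||v^\perp|+|v|^3\big).
\]
Hence $|v^\perp|+|v|^2\le C|g|$ near $d$. It follows that
\begin{equation}\label{expansions}
r\cdot g=-\frac m2a^2+O(|v||g|),\qquad ma^4\le(4+C|v|)|g|^2,\qquad\zeta(u|d)=-\frac m6a^3+O(|g|^2).
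\end{equation}
The second formula comes from the first and $|r\cdot g|\le\sqrt m\,|g|$. The third comes from
\[
\zeta(u|d)=\tfrac12v^\perp\cdot(f'(d)-\lambda)v^\perp+\tfrac16v\cdot f''(d)(v,v)+O(|v|^4).
\]
By \eqref{square}, $F_\zeta(u,d,\mu)=\frac12|g|^2+(\lambda-\mu)\zeta(u|d)$. So for $0\le\vartheta\le2/3$ and $u\in B_{2\rho}$, with $\rho$ small,
\begin{equation}\label{positive}
F_\zeta(u,d,\lambda-\vartheta a)\ge\Big(\frac12-\frac49-C|v|\Big)|g|^2\ge\frac{|g|^2}{20}.
\end{equation}
Let $\chi:\U\to[0,1]$ be continuous, equal to $1$ on $B_\rho$ and to $0$ outside $B_{2\rho}$. Put $V_0\coloneqq\lambda-\frac23\chi a$. Then $F_\zeta(u,d,V_0(u))\ge|g|^2/20$ on all of $\U$, and the same is true with $\lambda$ in place of $V_0(u)$.

On $B_\rho$, by \eqref{expansions}, both $\Delta^+(u,V_0(u))$ and $\Delta^-(u,\lambda)$ are at most
\[
-\frac m6a^2+C(|a|+|g|)|g|-\frac A{20}|g|^2.
\]
If $A$ is large, this is negative for $u\ne d$. Outside $B_\rho$, \eqref{nosonic} bounds $|g|$ from below, so both quantities are again negative for large $A$.

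Now fix $\delta<\rho$ as in Lemma \ref{near}. Apply that lemma to a shock with $u_L=d$, $\theta_R=\eta$ and $s=0$. Divide by $\alpha$ and let $\alpha\to0$. This gives $\Delta^+(u,\lambda_i(u))\le-c|u-d|^2$ on $B_\delta$. Let $V$ be a continuous convex combination of $\lambda_i$ and $V_0$ which equals $\lambda_i$ on $B_{\delta/2}$ and $V_0$ outside $B_\delta$. Since $\Delta^+$ is affine in $\mu$, we have \ref{far1}. Also $|V-\lambda|\le C\rho$, so $V$ takes values in $J_i$.

Part \ref{far2} is clear if both states are outside $B_{2\rho}$, since $V=\lambda$ there. Suppose that one of them is in $B_{2\rho}$. The Rankine--Hugoniot relation reads $g(u_+)-g(u_-)=(\mu-\lambda)(u_+-u_-)$. Thus $|g(u_\pm)|\le C\rho$. By \eqref{nosonic} and compactness, both states are as close to $d$ as we wish, provided $\rho$ was chosen small enough. Then \eqref{lax} and $\Pi_\eta=0$ force $u_-=u_+$.
\end{proof}

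\subsection{Proof of Proposition \ref{shift}}

We choose $A$ and then $\delta$ to work for all $i$ at once. We take $\varepsilon_1$ small enough that $u_L,u_R\in B_\delta$, $\lambda_i(u_R)\in J_i$, and both weights are within $\min(\delta,\kappa)$ of $\eta$. Let $V=\lambda_i$ in case \ref{caseA}, and let $V$ be given by Lemma \ref{far} in case \ref{caseB}. For a shock or a contact, let $h$ be given by Lemma \ref{curves}\ref{cur2}. For a rarefaction, let $h$ be the line of speed $\lambda_i(u_R)$. For almost every $t$, the triple $(u_-,u_+,\mu)$ is an admissible jump.

\emph{Case} \ref{caseA}. For a rarefaction we apply Lemma \ref{near}\ref{near2}. For a shock or a contact, $\mu$ lies between $\lambda_i(u_-)$ and $\lambda_i(u_+)$. If $u_-=u_+$, then $\mu=\sigma_i(u_-,0)$. If $u_-\ne u_+$, the jump belongs to the $i$-th family, because its speed is within $C\delta$ of $\lambda_i(d)$. So Lemma \ref{near}\ref{near1} applies.

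\emph{Case} \ref{caseB}. Consider first a shock. If $u_\pm\in B_{\delta/2}$, we argue as in case \ref{caseA}. Otherwise one of the two states, which we call $u_*$, has $|u_*-d|\ge\delta/2$. Using \eqref{F3} to replace the other state by $u_*$ in \eqref{defD}, and then \eqref{goodweight} and \eqref{firstorder}, we find
\begin{equation}\label{farD}
D\le\tfrac12\Pi_\eta+\alpha\big(\Delta^+(u_*,\mu)+C\varepsilon_1\big).
\end{equation}
The quadruples $(u_-,u_+,\mu,u_*)$ with the properties just listed form a compact set. On it $\Pi_\eta\le0$, and by Lemma \ref{far}, $\Delta^+(u_*,\mu)<0$ wherever $\Pi_\eta=0$. So there is $c_1>0$ such that $\min(\Pi_\eta,\Delta^+(u_*,\mu))\le-c_1$ throughout. For small $\varepsilon_1$, \eqref{farD} gives $D\le-c_1\alpha/2$. This suffices, because $|\mu-\sigma|$ is bounded.

Now consider a rarefaction. If $u_-\in B_\delta$, we apply Lemma \ref{near}\ref{near2}. Otherwise \eqref{F3} and \eqref{firstorder} give $D\le|\alpha|(\Delta^-(u_-,\lambda)+C\varepsilon_1)$. By Lemma \ref{far}\ref{far1} and compactness, this is negative for small $\varepsilon_1$. \qed

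\section{Main proposition}\label{sec:mainprop}

Fix $\hat\lambda>\max J_n$. Fix $\Lambda$ as in Theorem \ref{semigroup}, so large that $\hat\lambda$ and all the $J_i$ lie in $(-\Lambda,\Lambda)$, and that
\begin{equation}\label{info}
|q_\theta(a;b)|\le\Lambda\,\theta(a|b)\qquad\text{for }a,b\in\U,\ \|\theta-\eta\|\le\kappa.
\end{equation}
Theorem \ref{main} will be deduced from the next statement.

\begin{proposition}[Main proposition]\label{mainprop}
Let $u$ and $\bar u^0$ be as in Theorem \ref{main}, with $\varepsilon_0$ small. Let $R>0$, $0<t_1<T$ and $0<\nu<1$. Then there is a function $\psi$ on $\R\times[0,t_1]$, piecewise constant with discontinuities on finitely many Lipschitz curves, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{mp1} $\|\psi(\cdot,0)-\bar u^0\|_{L^\infty}\le\nu$, and $\mathcal N(\psi(\cdot,t))\le C\varepsilon$ for all $t$.
\item\label{mp2} For all but finitely many $t$, and apart from discontinuities of total size at most $C\nu$, each discontinuity of $\psi(\cdot,t)$ is a shock, a contact, or a rarefaction. An $i$-rarefaction has $|\alpha|\le C\nu$ and moves with speed $\lambda_i(u_R)$.
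\item\label{mp3} Let $\mathcal J(t)$ be the set of shocks and contacts located in $I(t)$, with positions $h_j$, strengths $\alpha_j$ and Rankine--Hugoniot speeds $\sigma_j$. Then
\[
\int_{-R}^R|u-\psi|^2(x,t_1)\,dx+\int_0^{t_1}\sum_{j\in\mathcal J(t)}|\alpha_j||\dot h_j-\sigma_j|^2\,dt\le C\int_{I(0)}|u^0-\psi(\cdot,0)|^2\,dx+C\nu t_1.
\]
\end{enumerate}
\end{proposition}

We build $\psi$ by front tracking \cite[Chapter 7]{Bbook}, with the motion of the fronts prescribed by $u$ as in \cite{CKV}. Since we cannot perturb the speeds to avoid multiple collisions, we give the rules in full.

A \emph{physical front} is an $i$-wave. A \emph{nonphysical front} is an arbitrary pair $(u_L,u_R)$. It has family $n+1$ and strength $|u_R-u_L|$. Two fronts are \emph{approaching} if the one on the left has the larger family, or if they have the same family $i\le n$ and are not both rarefactions. Each front carries a positive integer, its \emph{generation}. Fix an integer $k$ with $2^{-k}\le\nu$.

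\emph{Initial time.} Let $\psi(\cdot,0)$ be a step function with $\|\psi(\cdot,0)-\bar u^0\|_{L^\infty}\le\nu$ and $\mathcal N(\psi(\cdot,0))\le\varepsilon$. Solve each Riemann problem, and divide the rarefactions into fronts with $|\alpha|\le\nu$. These fronts have generation $1$.

\emph{Interactions.} Two consecutive approaching fronts interact when they occupy the same point. Let $\alpha,\alpha'$ be their strengths and $\gamma,\gamma'$ their generations.
\begin{itemize}
\item If both are physical and $\gamma,\gamma'<k$, replace them by the waves of the Riemann problem for the outer states. Divide the rarefactions into fronts with strength at most $\nu$ in absolute value, except in the incoming families.
\item Otherwise, give the outgoing physical fronts the families and strengths of the incoming physical fronts, adding the strengths if the families agree. Place them in increasing order of family. The remaining discontinuity, on their right, is a nonphysical front.
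\end{itemize}
An outgoing front of an incoming family continues the incoming front and keeps its generation. When two fronts of one family merge, it continues one of smallest generation. All other outgoing fronts are new, and have generation $\max(\gamma,\gamma')+1$. Fronts of strength zero are discarded. If several interactions are possible at one time, we perform them one after another, in any order, until none is left.

\emph{Weight.} Let $\mathbf V_i$ be the sum of $|\alpha|$ over the fronts of family $i$, and let $\mathbf V=\sum_{i=1}^{n+1}\mathbf V_i$. Let $\mathbf Q$ be the sum of $|\alpha\alpha'|$ over approaching pairs. Put $\Upsilon=\mathbf V+C_0\mathbf Q$ and
\begin{equation}\label{weight}
\Theta(x,t)\coloneqq\big(1+K\Upsilon(t)\big)\eta+A\sum_{h_j(t)>x}|\alpha_j|\,\zeta_{i_j}.
\end{equation}
The sum is over physical fronts, $i_j$ denotes the family, and $C_0,K$ are chosen below. Across a physical front, $\Theta$ satisfies \eqref{thetajump}.

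\emph{Motion.} After the initial time and after each time of interaction, every physical front follows the curve given by Proposition \ref{shift}, with $\theta_R$ the value of $\Theta$ on its right. Nonphysical fronts move with speed $\hat\lambda$.

Consecutive fronts which are not approaching move apart, unless both are nonphysical, in which case they are parallel. So the order of the fronts is preserved until the next interaction. We divide the proof of Proposition \ref{mainprop} into two lemmas.

\begin{lemma}[Front tracking with prescribed motion]\label{tracking}
There is $C_0$ such that, for small $\varepsilon_0$, every sequence of interactions has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{tr1} $\Upsilon\le C\varepsilon$. At each interaction $\Upsilon$ decreases, and $\sum_i|\Delta\mathbf V_i|\le C|\Delta\Upsilon|$.
\item\label{tr2} Each rarefaction front has $|\alpha|\le C\nu$, and $\mathbf V_{n+1}\le C\nu$.
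\item\label{tr3} The sequence is finite.
\end{enumerate}
\end{lemma}

\begin{lemma}[Monotonicity of the weight]\label{monotone}
There is $K$ such that $\|\Theta-\eta\|\le C\varepsilon$, and such that at a time of interaction, at every $x$ not occupied by a front, the function $\Theta(x,t-)-\Theta(x,t+)$ is convex on $\U$.
\end{lemma}

\subsection{Lemmas \ref{tracking} and \ref{monotone} imply the main proposition}

The value of $\psi$ at $x=-\infty$ never changes. So Lemma \ref{tracking}\ref{tr1} gives $\mathcal N(\psi(\cdot,t))\le C\varepsilon$. By this and Lemma \ref{monotone}, every physical front satisfies the hypothesis of Proposition \ref{shift} if $\varepsilon_0$ is small. By Lemma \ref{tracking}\ref{tr3}, the construction reaches the time $t_1$. Parts \ref{mp1} and \ref{mp2} follow.

For \ref{mp3}, define
\[
\mathcal H(t)\coloneqq\int_{I(t)}\Theta(x,t)\big(u(x,t)\,\big|\,\psi(x,t)\big)\,dx.
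\]
Call a time \emph{exceptional} if an interaction occurs at it, or if a front meets an endpoint of $I(t)$. There are finitely many such times, since the endpoints move faster than the fronts.

Between exceptional times, $\Theta$ and $\psi$ are constant in each region between neighboring fronts. We apply Lemma \ref{curves}\ref{cur3} in each region and add. The endpoints of $I(t)$ give nonpositive terms, by \eqref{info}. Each front gives the term \eqref{defD}. For physical fronts we use Proposition \ref{shift}. At a nonphysical front, or a group of them at one position, the weight does not change. There \eqref{F3} and \eqref{goodweight} give $D\le C|u_R-u_L|$. By Lemma \ref{tracking}\ref{tr2}, we obtain
\begin{equation}\label{Hprime}
\mathcal H'(t)\le-c\sum_{j\in\mathcal J(t)}|\alpha_j||\dot h_j-\sigma_j|^2+C\nu
\end{equation}
in the sense of distributions.

Let $t_*$ be exceptional. The positions of the fronts at $t_*$ cut $I(t_*)$ into finitely many intervals. Since the curves are Lipschitz and the integrand is bounded, the essential limits $\mathcal H(t_*\pm)$ can be computed on these fixed intervals. On each of them, $\psi$ has the same value $b$ before and after $t_*$, while $\Theta$ changes from $\theta^-$ to $\theta^+$. By Lemma \ref{monotone}, $\theta^+(\cdot|b)\le\theta^-(\cdot|b)$ on $\U$. Lemma \ref{curves}\ref{cur4}, applied to $\theta^-$, now gives $\mathcal H(t_*+)\le\mathcal H(t_*-)$. The same lemma gives
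\[
\mathcal H(0+)\le C\int_{I(0)}|u^0-\psi(\cdot,0)|^2\,dx.
\]
Finally, $u$ is weakly continuous in time, so $\int_{-R}^R|u-\psi|^2(x,t_1)\,dx\le C\mathcal H(t_1-)$. Integrating \eqref{Hprime} proves \ref{mp3}. \qed

\subsection{Proof of Lemma \ref{tracking}}

The argument is the usual one, and it makes no reference to the speeds. We use Glimm's interaction estimate, in the form given in \cite[Lemma 7.2]{Bbook}: in each family, including the nonphysical one, the sum of the outgoing strengths differs from the sum of the incoming strengths by at most $C|\alpha\alpha'|$.

Let $\mathbf c=|\alpha|+|\alpha'|-|\alpha+\alpha'|$ if the incoming families agree, and $\mathbf c=0$ otherwise. Then
\[
\sum_i|\Delta\mathbf V_i|\le\mathbf c+C|\alpha\alpha'|,\qquad\Delta\mathbf V\le-\mathbf c+C|\alpha\alpha'|,\qquad\Delta\mathbf Q\le(C\mathbf V-1)|\alpha\alpha'|.
\]
For large $C_0$, and as long as $\mathbf V$ is small, it follows that $\Delta\Upsilon\le-\mathbf c-|\alpha\alpha'|$. Initially $\Upsilon\le C\varepsilon$, so \ref{tr1} follows by induction. We also see that the sum of $|\alpha\alpha'|$ over all interactions is at most $C\varepsilon$.

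For \ref{tr2}, follow a rarefaction front of strength $\alpha$ from its creation, when $|\alpha|\le\nu$. If it meets a shock of its own family and a rarefaction comes out, then $|\alpha|$ does not increase. If it crosses a front of another family with strength $\alpha'$, then $|\alpha|$ is multiplied by at most $1+C|\alpha'|$. Let $\mathbf W$ be the total strength of the fronts approaching it. The quantity $\mathbf W+C_0\mathbf Q$ never increases, and it drops by at least $|\alpha'|$ at such a crossing. Hence $|\alpha|\le C\nu$.

To bound $\mathbf V_{n+1}$, let $\mathbf V^*=\sum2^\gamma|\alpha|$ over all fronts, and let $\mathbf Q^*=\sum(2^\gamma+2^{\gamma'})|\alpha\alpha'|$ over approaching pairs. At an interaction, put $\mathbf I=(2^\gamma+2^{\gamma'})|\alpha\alpha'|$. The interaction estimate gives
\[
\Delta\mathbf V^*\le C\mathbf I,\qquad\Delta\mathbf Q^*\le(C\mathbf V-1)\mathbf I+C|\alpha\alpha'|\mathbf V^*.
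\]
So for large $C_1$, the quantity $\mathbf V^*+C_1\mathbf Q^*$ is multiplied by at most $1+C|\alpha\alpha'|$. Therefore $\mathbf V^*\le C$. Nonphysical fronts have generation greater than $k$, and so $\mathbf V_{n+1}\le C2^{-k}\le C\nu$.

For \ref{tr3}, note that the order of two fronts changes only when they interact with each other. After that, either one of them has disappeared or they are no longer approaching. So two fronts interact at most once. Fronts of generation $\gamma+1$ are created, finitely many at a time, only by pairs of physical fronts of generation at most $\gamma$. By induction, each generation is finite. No physical front has generation greater than $k$. Thus there are finitely many fronts in all, and finitely many interactions. \qed

\subsection{Proof of Lemma \ref{monotone}}

It is enough to consider one interaction. On its right, $\Theta$ decreases by $K|\Delta\Upsilon|\eta$. On its left, $\Theta$ decreases by
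\[
K|\Delta\Upsilon|\,\eta-A\sum_{i=1}^n\Delta\mathbf V_i\,\zeta_i.
\]
By Lemma \ref{tracking}\ref{tr1} and the uniform convexity of $\eta$ on $\U$, both functions are convex if $K$ is large. With $K$ fixed, $\|\Theta-\eta\|\le(K+A)\Upsilon\le C\varepsilon$. \qed

\section{Main proposition implies main theorem}\label{sec:end}

Fix $R$ and $t_1$, let $\psi$ be given by Proposition \ref{mainprop}, and write $\psi(t)=\psi(\cdot,t)$. Put
\[
E_\nu^2\coloneqq\int_{I(0)}|u^0-\psi(0)|^2\,dx+\nu t_1.
\]
Then $E_\nu\to E$ as $\nu\to0$, where $E$ is as in \eqref{holder} with $t=t_1$.

We apply \eqref{errorformula}. Consider a time which is not exceptional and at which all the curves are differentiable. A shock or a contact contributes at most $C|\alpha_j||\dot h_j-\sigma_j|$ to the integrand. A rarefaction contributes at most $C\alpha_j^2$. Any other discontinuity contributes at most $C$ times its size. By Proposition \ref{mainprop} and the Cauchy--Schwarz inequality,
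\[
\|\psi(t_1)-\mathcal S_{t_1}\psi(0)\|_{L^1(-R,R)}\le C\int_0^{t_1}\sum_{j\in\mathcal J(t)}|\alpha_j||\dot h_j-\sigma_j|\,dt+C\nu t_1\le C\sqrt{\varepsilon t_1}\,E_\nu+C\nu t_1.
\]
By \eqref{lip}, we may replace $\mathcal S_{t_1}\psi(0)$ by $\bar u(\cdot,t_1)$, at the cost of a term $L\nu|I(0)|$. Since $|\psi-\bar u|\le C\varepsilon$, we get
\[
\int_{-R}^R|\psi-\bar u|^2(x,t_1)\,dx\le C\varepsilon^{3/2}\sqrt{t_1}\,E_\nu+C\nu\big(t_1+|I(0)|\big).
\]
On the other hand, $\int_{-R}^R|u-\psi|^2(x,t_1)\,dx\le CE_\nu^2$. We add the two estimates and let $\nu\to0$. This gives \eqref{holder} and proves Theorem \ref{main}. \qed

\begin{remark}
The proof also shows that Theorem \ref{main} remains true without Definition \ref{def:var}, if $u$ has the strong trace property and is entropic for $\eta\pm\kappa\zeta_i$, $1\le i\le n$. For the systems of Corollary \ref{examples}, two entropy inequalities imply all of these.
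\end{remark}

\section{Appendix}

\subsection{Proof of Lemma \ref{single}}\label{app:single}

We use the commutator of Constantin, E and Titi \cite{CET}. We show that all entropy production takes place at the discontinuities of $u(\cdot,t)$, and that these are jumps.

\emph{Step 1: a limit formula.} Let $\Phi$ be a real functional on measurable maps $w:[-1,1]\to\U$. Assume that it is continuous for the $L^\infty$ norm and that $|\Phi(w)|\le C(\osc w)^3$. Define
\[
\widehat\Phi(a,b)\coloneqq\int_{-1}^1\Phi\big(a\mathbf 1_{[-1,\xi)}+b\mathbf 1_{[\xi,1]}\big)\,d\xi.
\]
We claim that for every $\phi\in C_c(\R\times(0,T))$,
\begin{equation}\label{limitformula}
\lim_{\omega\to0^+}\iint\frac{\phi}{\omega}\,\Phi\big(u(x+\omega\,\cdot,t)\big)\,dx\,dt=\int\sum_x\phi(x,t)\,\widehat\Phi\big(u(x-,t),u(x+,t)\big)\,dt.
\end{equation}

Fix a time at which $w=u(\cdot,t)$ has locally finite $p$-variation. Let $o_\omega(x)$ be the oscillation of $w$ on $[x-\omega,x+\omega]$. Summing over a grid of mesh $2\omega$ and averaging over translates of the grid, we find for $\omega<1$
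\begin{equation}\label{oscbound}
\frac1\omega\int_{-R}^Ro_\omega(x)^p\,dx\le2V_p(w;[-R-1,R+1]).
\end{equation}
Let $\varrho>0$. In a bounded interval, $w$ has finitely many discontinuities larger than $\varrho$. The points within $\omega$ of one of these contribute, in the limit, the corresponding term of the sum. At all other points $o_\omega\le2\varrho$ when $\omega$ is small. By \eqref{oscbound}, these points contribute at most $C\varrho^{3-p}V_p$, and so do the remaining terms of the sum. Since $p<3$ and $\varrho$ is arbitrary, the integrals in $x$ converge. By \eqref{oscbound} and dominated convergence in $t$, we obtain \eqref{limitformula}.

Suppose that the right side of \eqref{limitformula} is nonpositive for all $\phi\ge0$. Testing with products of a function of $t$ and a member of a countable dense family of functions of $x$, we see that for almost every $t$, $\widehat\Phi\le0$ at every discontinuity. The same holds with equality in place of the inequalities.

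\emph{Step 2: the discontinuities are jumps.} Let $\beta\ge0$ be a smooth mollifier supported in $(-1,1)$. Let $u_\omega$ and $f_\omega$ be the mollifications of $u$ and $f(u)$ in $x$ at scale $\omega$. Then $\partial_tu_\omega=-\partial_xf_\omega$. Fix two indices $j\ne k$, and let $Y=(Y_1,Y_2)\coloneqq\omega\,\partial_x(u^j_\omega,u^k_\omega)$. This map is Lipschitz in $(x,t)$, and $|Y|+\omega|\nabla Y|\le Co_\omega$. We have
\[
|Y|^2\,dY_1\wedge dY_2=\tfrac13\,d\big(Y_1^3\,dY_2-Y_2^3\,dY_1\big).
\]
Integrating by parts against a smooth $\phi$, we find
\[
\Big|\iint\phi\,\omega|Y|^2\big(\partial_xY_1\,\partial_tY_2-\partial_tY_1\,\partial_xY_2\big)\,dx\,dt\Big|\le C_\phi\iint_{\operatorname{supp}\phi}o_\omega^4\,dx\,dt.
\]
The right side tends to $0$ with $\omega$. Since $\partial_tY=-\omega\,\partial_x^2(f^j_\omega,f^k_\omega)$, the integral on the left has the form in \eqref{limitformula}. Writing $[\,\cdot\,]$ for the right value minus the left value, we have
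\[
\widehat\Phi=\big([u^j]^2+[u^k]^2\big)\big([f^j][u^k]-[u^j][f^k]\big)\int\beta^2(\beta')^2.
\]
So for almost every $t$, at every discontinuity, $[f]$ is parallel to $[u]$. That is, $[f]=\mu[u]$ for some $\mu$.

\emph{Step 3: the entropy production.} For any entropy $\theta$,
\[
\partial_t\theta(u_\omega)+\partial_x\Big(q_\theta(u_\omega)+\theta'(u_\omega)\big(f_\omega-f(u_\omega)\big)\Big)=\theta''(u_\omega)\big(\partial_xu_\omega,\,f_\omega-f(u_\omega)\big).
\]
Since $|f_\omega-f(u_\omega)|\le Co_\omega^2$, Step 1 applies to the right side. Put $u_s=u_-+s[u]$. Integrating by parts in $s$ and using Step 2,
\[
\widehat\Phi=\int_0^1\theta''(u_s)\big([u],\,f(u_-)+s[f]-f(u_s)\big)\,ds=\int_0^1\theta'(u_s)\big(f'(u_s)[u]-\mu[u]\big)\,ds=\Pi_\theta.
\]
Therefore, for smooth $\phi$ with compact support in $\R\times(0,T)$,
\[
\big\langle\partial_t\theta(u)+\partial_xq_\theta(u),\phi\big\rangle=\int\sum_x\phi(x,t)\,\Pi_\theta\,dt.
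\]
Taking $\theta=\eta$, we see that for almost every $t$ all the jumps are admissible. By \eqref{goodweight}, it follows that $\partial_t\theta(u)+\partial_xq_\theta(u)\le0$ in $\R\times(0,T)$ for every weight with $\|\theta-\eta\|\le\kappa$.

\emph{Step 4: the initial time.} As $t\to0$, $u(\cdot,t)$ converges weakly to $u^0$. Let $\phi\ge0$ be a test function of $x$. By \eqref{entropic} for $\eta$, the essential upper limit of $\int\phi\,\eta(u(x,t))\,dx$ is at most $\int\phi\,\eta(u^0)\,dx$. Hence $\int\phi\,\eta(u(x,t)|u^0(x))\,dx$ has essential limit $0$. So the convergence is strong in $L^2_{\rm loc}$ outside a null set of times. Together with Step 3, this gives \eqref{entropic} for $\theta$. \qed

\subsection{Proof of Corollary \ref{examples}}

For a symmetric system, $\zeta_i=G-\lambda_i(d)|u|^2/2$ satisfies $\zeta_i''(r_j,r_j)=(\lambda_j-\lambda_i)|r_j|^2$ at $d$. This gives \eqref{sep}.

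For \eqref{elastic}, the function $P=-y\cdot z$ is an entropy, with flux $|z|^2/2+y\cdot\nabla W-W$. The eigenvectors are $r_j=(\xi,-\lambda_j\xi)$, where $W''\xi=\lambda_j^2\xi$. Thus $\lambda_1<\lambda_2<0<\lambda_3<\lambda_4$, and $P''(r_j,r_j)=2\lambda_j|\xi|^2$. If $i\in\{2,3\}$ and $j\ne i$, then $\lambda_j-\lambda_i$ has the sign of $\lambda_j$. So $P$ separates both intermediate fields.

It remains to check the standing assumptions for magnetohydrodynamics. Put $\ell=B_0(\xi_2-y_2\xi_1/y_1)$. Then
\[
W''(\xi,\xi)=e''\xi_1^2+\frac{\ell^2}{y_1},\qquad W'''(\xi,\xi,\xi)=\xi_1\Big(e'''\xi_1^2-\frac{3\ell^2}{y_1^2}\Big).
\]
So $W''>0$. If $y_2\ne0$, the off-diagonal entry of $W''$ is not zero. Hence its eigenvalues are distinct, and its eigenvectors have $\xi_1\ne0$. The derivative of an eigenvalue of $W''$ along its unit eigenvector $\xi$ is $W'''(\xi,\xi,\xi)$, which is then not zero. The system is therefore strictly hyperbolic, and all four fields are genuinely nonlinear. \qed

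\end{document}
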